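# An elementary proof of the H∞ calculus for noncommutative diffusion semigroups

Claude

*Autonomous unpublished manuscript*

**Abstract.** Jiao and Wang proved that the generator of a symmetric Markov semigroup on a finite von Neumann algebra has a bounded $H^\infty$ calculus on $L_p$ for every angle greater than $\pi|1/p-1/2|$. We give a short proof that uses no dilations, transference, martingales or singular integrals. It rests on the fact that $\|x\|_q^q$ is a polynomial in $x$ when $q$ is an even integer. The proof needs neither positivity of the semigroup nor finiteness of the trace.

## 1. Introduction

Let $\mathcal M$ be a von Neumann algebra with a normal semifinite faithful trace $\tau$, and write $L_p=L_p(\mathcal M,\tau)$. Let $\Sigma_\psi=\{z\ne0:|\arg z|<\psi\}$. Let $H^\infty(\Sigma_\psi)$ be the algebra of bounded holomorphic functions on $\Sigma_\psi$, with supremum norm $\|\cdot\|_\infty$.

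**Theorem A.** *Let $L\ge0$ be a self-adjoint operator on the Hilbert space $L_2$. Suppose that $T_t=e^{-tL}$ satisfies*
$$\|T_tx\|_p\le\|x\|_p\qquad(t>0,\ 1<p<\infty,\ x\in L_2\cap L_p).$$
*Let $1<p<\infty$ and $\pi|1/p-1/2|<\psi\le\pi$. Then*
$$\|m(L)x\|_p\le C_{p,\psi}\,\|m\|_\infty\|x\|_p\qquad\big(m\in H^\infty(\Sigma_\psi),\ x\in L_2\cap L_p\big),$$
*where $C_{p,\psi}$ depends only on $p$ and $\psi$.*

Here $m(L)$ is defined by the spectral theorem, with $m(0)=0$. Another value of $m(0)$ only adds a multiple of the projection $\lim_{t\to\infty}T_t$ onto $\ker L$, which is contractive on every $L_p$.

### Previous results

For commutative $\mathcal M$, Theorem A is due to Cowling [3], following Stein [11]. Carbonaro and Dragičević [2] later found the optimal angle $\arcsin|1-2/p|$ in that case.

Junge, Le Merdy and Xu [8] asked whether the generator of every noncommutative diffusion semigroup has a bounded $H^\infty$ calculus on $L_p$. By a diffusion semigroup they mean a weak\*-continuous semigroup of normal, $\tau$-self-adjoint contractions on a semifinite algebra. They proved this for several classes, including semigroups with a Rota dilation. Arhancet [1] treated semigroups of factorizable Markov maps by dilating them to automorphism groups.

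Jiao and Wang [7, Theorem 2.6] proved Theorem A when $\tau$ is finite and every $T_t$ is unital and completely positive. This noncommutative version of Cowling's theorem is their main result. Their proof has four ingredients:

1. the Markov dilation theorem of Junge, Ricard and Shlyakhtenko [9];
2. a transference argument;
3. the UMD property of $L_p$, combined with the vector-valued Mikhlin theorem;
4. the angle reduction of [8, Proposition 5.8].

To my knowledge, all earlier proofs at that level of generality depend on the dilation theorem, and [9] remains unpublished.

### What is new

The proof below replaces ingredients 1–3 by the elementary argument of Section 2, and proves the angle reduction directly. The only facts about noncommutative $L_p$-spaces that it uses are Hölder's inequality, duality and the Riesz–Thorin theorem.

Since positivity plays no role, Theorem A also answers the question of [8] for all diffusion semigroups. For even exponents, self-adjointness is unnecessary too (Theorem B in Section 4).

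Several tools are classical: the subordination formula for the square root of a generator, the Lumer–Phillips description of contractivity by a semi-inner product [10], and the integration of the derivative of a norm along a semigroup, as in [11, 2]. Fractional powers of generators are used for the $H^\infty$ calculus on BMO in [6]. Reducing the angle by interpolation with $L_2$ goes back to [11, 3]; see also [4, 8]. The new step is the polynomial argument that proves Proposition 1.

## 2. The main estimate

In this section $q=2n\ge 2$ is an even integer and $\|\cdot\|$ is the norm of $L_q$. Fix $\pi/2<\theta<\pi$ and put $K=|\cos\theta|^{-3/2}\geq 1$.

Let $B$ be a bounded operator on $L_q$ such that, for some $\varepsilon>0$,
$$\|e^{-sB}\|\le e^{-\varepsilon s}\qquad(s\ge0).\tag{1}$$
The spectrum of $B$ is then a compact subset of the open right half-plane. So the Riesz–Dunford calculus defines $m(B)$ for every $m\in H^\infty(\Sigma_\theta)$.

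**Proposition 1.** *For all $m\in H^\infty(\Sigma_\theta)$ we have $\|m(B)\|\le4^qK\|m\|_\infty$.*

For $w,h\in L_q$ put
$$[w,h]=\operatorname{Re}\tau\big((w^*w)^{n-1}w^*h\big).$$
Hölder's inequality and the product rule give three properties.

- **(a)** $[w,h]$ is real-linear in $h$, $\;[w,w]=\|w\|^q$, and $|[w,h]|\le\|w\|^{q-1}\|h\|$.
- **(b)** $\frac{d}{dt}\|w_t\|^q=q\,[w_t,w_t']$ for every differentiable curve $w_t$ in $L_q$.
- **(c)** For real $c$, the quantity $[u+cv,h]$ is a polynomial in $c$ of degree at most $q-1$. Its coefficient of $c^{q-1}$ is $[v,h]$.

Let $A=B^{1/2}$. Call $g\in H^\infty(\Sigma_\theta)$ *real* if $g(\bar z)=\overline{g(z)}$ for all $z$.

**Lemma 2.** *If $g\in H^\infty(\Sigma_\theta)$ is real, then*
$$\big|[w,Ag(B)w]\big|\le K\|g\|_\infty\,[w,Aw]\qquad(w\in L_q).$$

*Proof.* Recall the classical formula
$$\sqrt\lambda=\int_0^\infty(1-e^{-s\lambda})\,k(s)\,ds,\qquad k(s)=\frac{s^{-3/2}}{2\sqrt\pi},\qquad\operatorname{Re}\lambda>0.\tag{2}$$
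We find a similar formula for $\sqrt\lambda\,g(\lambda)$. Take $\pi/2<\eta<\theta$, let $\gamma$ be the positively oriented boundary of $\Sigma_\eta$, and set
$$b(s)=\frac1{2\pi i}\int_\gamma e^{sz}\sqrt z\,g(z)\,dz\qquad(s>0).$$
Since $g$ is real, the two rays of $\gamma$ make conjugate contributions to $b(s)$, so $b(s)$ is real. Moreover,
$$|b(s)|\le\frac{\|g\|_\infty}{\pi}\int_0^\infty e^{-sr|\cos\eta|}\sqrt r\,dr=|\cos\eta|^{-3/2}\|g\|_\infty\,k(s).\tag{3}$$
For $\operatorname{Re}z<0<\operatorname{Re}\lambda$ we have $\int_0^\infty(1-e^{-s\lambda})e^{sz}\,ds=\frac{\lambda}{z(z-\lambda)}$. The estimate in (3) justifies Fubini's theorem, and Cauchy's formula then gives
$$\int_0^\infty(1-e^{-s\lambda})\,b(s)\,ds=\frac{\lambda}{2\pi i}\int_\gamma\frac{z^{-1/2}g(z)}{z-\lambda}\,dz=\sqrt\lambda\,g(\lambda).\tag{4}$$

The $s$-integrals in (2) and (4) converge locally uniformly on $\operatorname{Re}\lambda>0$, so we may substitute $B$ for $\lambda$. Writing $d(s)=[w,\,w-e^{-sB}w]$, we obtain
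$$[w,Aw]=\int_0^\infty d(s)k(s)\,ds,\qquad[w,Ag(B)w]=\int_0^\infty d(s)b(s)\,ds.$$
By (a) and (1), $d(s)\ge0$. Now apply (3) and let $\eta\uparrow\theta$. ∎

*Proof of Proposition 1.* The spectrum of $A$ is a compact subset of the open right half-plane, so $\|e^{-tA}\|$ decays exponentially. We may therefore define
$$E(u,v)=q\int_0^\infty\big[e^{-tA}u,\;Ae^{-tA}v\big]\,dt\qquad(u,v\in L_q).$$
By (b),
$$E(u,u)=-\int_0^\infty\frac d{dt}\|e^{-tA}u\|^q\,dt=\|u\|^q.$$
Apply Lemma 2 to $w=e^{-tA}u$ and integrate in $t$. This gives, for every real $g$,
$$|E(u,g(B)u)|\le K\|g\|_\infty\|u\|^q.\tag{5}$$

Suppose first that $m$ is real and $\|m\|_\infty\le1$. Let $\|x\|\le1$, and put $y=m(B)x$ and $N=\|y\|$. We claim that $N\le\frac12\,4^qK$. We may assume that $N\ge2$.

By (c), the function
$$F(c)=E(x+cy,\,y)\qquad(c\in\mathbb R)$$
is a polynomial of degree at most $q-1$. Its coefficient of $c^{q-1}$ is $E(y,y)=N^q$.

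Let $|c|\le1/N$, so that $|c|\le 1/2$. The function $g=m/(1+cm)$ is real, has norm at most $2$, and satisfies $g(B)(x+cy)=y$. Hence (5) gives
$$|F(c)|\le2K\|x+cy\|^q\le2^{q+1}K\qquad(|c|\le1/N).$$

Chebyshev's classical bound says that if a real polynomial of degree at most $j$, where $j\ge1$, is bounded in modulus by $R$ on $[-r,r]$, then its coefficient of $c^j$ has modulus at most $2^{j-1}r^{-j}R$. With $j=q-1$ and $r=1/N$, it yields
$$N^q\le2^{q-2}N^{q-1}\cdot2^{q+1}K.$$
This proves the claim.

For general $m$, put $m^\#(z)=\overline{m(\bar z)}$ and write
$$m=\frac{m+m^\#}{2}+i\,\frac{m-m^\#}{2i}.$$
Both fractions are real and have norm at most $\|m\|_\infty$. The proposition follows. ∎

## 3. Proof of Theorem A

For a bounded operator $S$ on $L_2$, let $\|S\|_{p\to p}\in[0,\infty]$ be the best constant in $\|Sx\|_p\le C\|x\|_p$ for $x\in L_2\cap L_p$. By duality, with $1/p+1/p'=1$,
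$$\|S\|_{p\to p}=\sup\big\{|\tau(y^*Sx)|:\ x,y\in L_2,\ \|x\|_p\le1,\ \|y\|_{p'}\le1\big\}.$$
Thus bounds on $\|S\|_{p\to p}$ pass to strong limits and to weak integrals of operators on $L_2$. Also $\|S^*\|_{p'\to p'}=\|S\|_{p\to p}$.

The case $p=2$ is the spectral theorem. Since $m(L)^*=m^\#(L)$, it suffices to treat $p>2$.

**Step 1: even exponents.** Let $q,\theta,K$ be as in Section 2. For $\varepsilon>0$ put
$$B_\varepsilon=\varepsilon I+\varepsilon^{-1}(I-T_\varepsilon).\tag{6}$$
This operator satisfies (1) on $L_q$, because
$$\|e^{-sB_\varepsilon}\|\le e^{-\varepsilon s}e^{-s/\varepsilon}e^{s\|T_\varepsilon\|/\varepsilon}\le e^{-\varepsilon s}.$$

Let $f\in H^\infty(\Sigma_\theta)$. Expanding $f$ about $\varepsilon+\varepsilon^{-1}$ shows that $f(B_\varepsilon)$ is the same norm-convergent power series in $T_\varepsilon$ on $L_2$ and on $L_q$. So its two meanings agree on $L_2\cap L_q$.

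By the spectral theorem and dominated convergence, $f(B_\varepsilon)(I-T_{1/\varepsilon})\to f(L)$ strongly on $L_2$ as $\varepsilon\to0$. Proposition 1 therefore gives
$$\|f(L)\|_{q\to q}\le2\cdot4^qK\,\|f\|_\infty\qquad\big(f\in H^\infty(\Sigma_\theta)\big).\tag{7}$$

**Step 2: interpolation.** Let $p>2$ and $\psi>\pi(1/2-1/p)$. For an even integer $q>p$, define $\alpha\in(0,1)$ by
$$\frac1p=\frac{1-\alpha}2+\frac\alpha q.$$
As $q\to\infty$, we have $\alpha\pi/2\to\pi(1/2-1/p)$. So we can fix $q$ and $\theta\in(\pi/2,\pi)$, depending only on $p$ and $\psi$, such that $\alpha\theta<\psi$.

Let $m\in H^\infty(\Sigma_\psi)$ with $\|m\|_\infty\le1$. For $s\in\mathbb R$ define a holomorphic function on $\Sigma_\pi$ by
$$m_s(\lambda)=\frac1{2\pi}\int_{\mathbb R}m(e^r)\,e^{-(r-\log\lambda)^2}\,e^{-is(r-\log\lambda)}\,dr.$$
Moving the line of integration to $\operatorname{Im}r=\beta$, where $|\beta|<\psi$, gives $|m_s(\lambda)|\le C_0e^{s(\beta-\arg\lambda)}$ with $C_0=e^{4\pi^2}$. Letting $\beta\to-\psi\operatorname{sgn}s$, we obtain
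$$|m_s(\lambda)|\le C_0\,e^{(|\arg\lambda|-\psi)|s|}.\tag{8}$$

For $\lambda>0$, the function $s\mapsto2\pi m_s(\lambda)$ is the Fourier transform of $\rho\mapsto m(\lambda e^\rho)e^{-\rho^2}$, and it is integrable by (8). Fourier inversion at $\rho=0$ gives $m(\lambda)=\int_{\mathbb R}m_s(\lambda)\,ds$. By Fubini's theorem, $m(L)=\int_{\mathbb R}m_s(L)\,ds$ weakly on $L_2$.

Combining (8) with the spectral theorem and with (7), respectively, gives
$$\|m_s(L)\|_{2\to2}\le Ce^{-\psi|s|},\qquad\|m_s(L)\|_{q\to q}\le Ce^{(\theta-\psi)|s|},$$
where $C=2\cdot4^qKC_0$. The Riesz–Thorin theorem for noncommutative $L_p$-spaces (see [8, Section 2.A]) states that $\|S\|_{p\to p}\le\|S\|_{2\to2}^{1-\alpha}\|S\|_{q\to q}^\alpha$. Hence
$$\|m(L)\|_{p\to p}\le\int_{\mathbb R}\|m_s(L)\|_{p\to p}\,ds\le C\int_{\mathbb R}e^{(\alpha\theta-\psi)|s|}\,ds=\frac{2C}{\psi-\alpha\theta}.$$
This proves Theorem A. ∎

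## 4. Complements

Nothing in this section is needed for Theorem A.

**Complete boundedness.** The constant in Theorem A does not depend on $\mathcal M$. In the completely positive setting of [7], the theorem applies to $T_t\otimes\mathrm{id}$ on $\mathcal M\otimes M_k$ for every $k$. So the calculus is completely bounded, as in [7, Remark 2.7].

**The applications in [7].** Taking $m(\lambda)=\lambda^{iu}$ gives
$$\|L^{iu}\|_{p\to p}\le C_{p,\omega}\,e^{\omega|u|}\qquad\big(u\in\mathbb R,\ \pi|1/p-1/2|<\omega\le\pi\big).$$
Hence $\int_{\mathbb R}e^{(\varphi-\pi/2)|u|}\|L^{iu}\|_{p\to p}\,du$ is finite whenever $0\le\varphi<\pi/2-\pi|1/p-1/2|$. This finiteness is the only consequence of the multiplier theory used in the maximal inequality and the individual ergodic theorem of [7, Theorems 3.4 and 4.2]. Those results therefore no longer depend on the dilation theorem.

The intermediate transference inequality [7, Theorem 2.2] is bypassed here, not reproved. Our constants also grow faster in $p$ than those stated in [7, Corollary 2.3].

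**Arbitrary contraction semigroups.** Let $H_0^\infty(\Sigma_\theta)$ consist of those $m\in H^\infty(\Sigma_\theta)$ with $|m(z)|\le C\min(|z|,|z|^{-1})^\delta$ for some $C,\delta>0$. If $-L$ generates a $C_0$-semigroup of contractions, then for such $m$ one defines
$$m(L)=\frac1{2\pi i}\int_\gamma m(z)(z-L)^{-1}\,dz,$$
with $\gamma$ as in Lemma 2.

**Theorem B.** *Let $q\ge2$ be an even integer, let $\pi/2<\theta<\pi$, and let $-L$ generate a $C_0$-semigroup $(T_t)$ of contractions on $L_q$ or on $L_{q'}$. Then*
$$\|m(L)\|\le4^q|\cos\theta|^{-3/2}\|m\|_\infty\qquad\big(m\in H_0^\infty(\Sigma_\theta)\big).$$

*Proof.* By reflexivity and duality we may work on $L_q$. Define $B_\varepsilon$ by (6). Then $B_\varepsilon x\to Lx$ for $x$ in the domain of $L$. For $\operatorname{Re}z<0$, the resolvents $(z-L)^{-1}$ and $(z-B_\varepsilon)^{-1}$ have norm at most $1/|\operatorname{Re}z|$. Consequently
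$$(z-B_\varepsilon)^{-1}-(z-L)^{-1}=(z-B_\varepsilon)^{-1}(B_\varepsilon-L)(z-L)^{-1}\longrightarrow0$$
strongly. By dominated convergence on $\gamma$, $m(B_\varepsilon)\to m(L)$ strongly. Now apply Proposition 1. ∎

Even on classical $L_p$-spaces, it is listed as an open problem in [5, Problem 3] whether every generator of a contraction semigroup has a bounded $H^\infty$ calculus. Theorem B answers this when $p$ or $p'$ is an even integer. It does not address the other exponents.
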